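# Level spacing for continuum random Schrödinger operators by concavity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dietlein and Elgart proved that a continuum alloy-type random Schrödinger operator on a cube of side $L$ has two low-lying eigenvalues closer than $\delta$ with probability at most $CL^{2d}\exp(-|\log\delta|^{1/(9d)})$. We give a short proof that uses only the variational principle, the Poincaré inequality on a cube, and Markov's inequality. It needs no localization and gives the bound $CL^{4d}\delta$, which implies theirs. The same idea gives a Minami estimate that is quadratic in the length of the energy interval, for every bounded single-site density.

## 1. Setting and results

### 1.1 The model

Fix $d\ge1$ and positive constants $\mu,R,v_+,V_-,\rho_+$. For $L\ge1$ and $k\in\mathbb Z^d$, put
$$
\Lambda=(-L/2,L/2)^d,\qquad Q_k=k+(-R/2,R/2)^d .
$$
On $L^2(\Lambda)$, with Dirichlet boundary conditions, consider
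$$
H_\omega=-\mu\Delta+\sum_{k\in\mathbb Z^d}\omega_kV_k
$$
under the following assumptions.

* **(A1)** $0\le V_k\le v_+\mathbf 1_{Q_k}$ almost everywhere.
* **(A2)** $\sum_kV_k\ge V_-$ almost everywhere.
* **(A3)** The $\omega_k$ are independent, take values in $[0,1]$, and have densities bounded by $\rho_+$.

This includes the model $(V_1)$–$(V_3)$ of Dietlein and Elgart [DE]. Only the sites in $\Gamma=\{k:Q_k\cap\Lambda\neq\emptyset\}$ matter. Their number satisfies
$$
N:=|\Gamma|\le(L+R+1)^d .
$$
Let $E_1(\omega)\le E_2(\omega)\le\cdots$ be the eigenvalues of $H_\omega$, repeated according to multiplicity. Define
$$
\operatorname{spac}_E(H_\omega)=\inf\{E_{j+1}(\omega)-E_j(\omega):\ E_{j+1}(\omega)\le E\},
$$
with $\inf\emptyset=\infty$.

### 1.2 Previous results

For the lattice Anderson model, Minami [Mi] bounded the probability of two eigenvalues in an interval $I$ by $C(L^d|I|)^2$. His proof uses that each coupling multiplies a rank-one operator, which fails in the continuum. A continuum version was stated in [CGK], but its authors later reported an error in the proof. Klopp [Kl] obtained a Minami-type estimate in the one-dimensional continuum.

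In general dimension, the best results I know are those of [DE]. I use the numbering of the arXiv version. Let
$$
E_{\rm sp}=\frac{\mu\pi^2V_-}{2R^2(2R+1)^dv_+},
$$
and let $E_{\rm loc}$ be an energy below which fractional-moment localization holds. The main theorem of [DE] is the following.

**Theorem** ([DE, Theorem 2.1]). *For $E<\min\{E_{\rm sp},E_{\rm loc}\}$ there is $C$ such that, for all large $L$ and all $0<\delta<1$,*
$$
\mathbb P\big(\operatorname{spac}_E(H_\omega)<\delta\big)\le CL^{2d}\exp\big(-|\log\delta|^{1/(9d)}\big). \tag{1}
$$

If the single-site density is also Lipschitz and bounded below on $[0,1]$, they prove two further estimates without localization [DE, Theorems 2.2 and 2.4]. For every $K>0$,
$$
\mathbb P\big(\operatorname{spac}_E(H_\omega)<\delta\big)\le C_KL^{2d}|\log\delta|^{-K}\qquad(E<E_{\rm sp}), \tag{2}
$$
$$
\mathbb P\big(\operatorname{tr}\mathbf 1_{[\lambda-\delta,\lambda+\delta]}(H_\omega)\ge2\big)\le C_KL^{4d}\delta\,|\log\delta|^{-K}\qquad(\lambda\le E<E_{\rm M}), \tag{3}
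$$
where $E_{\rm M}\le E_{\rm sp}$ is an explicit threshold.

The proof of (1) in [DE] isolates clusters of eigenvalues using localization and Wegner's estimate. It splits each cluster by an iterated Feynman–Hellmann argument. It then applies a Cartan estimate to the discriminant of the cluster, on each cell of a partition of configuration space. Herschenfeld and Hislop [HH] carried out the same cluster-splitting and Cartan argument for higher-rank lattice models. I know of no other proof of (1).

**The meaning of $R$.** In [DE] the support condition is written $V_0\le v_+\chi_{B_R(0)}$, and $B_R(0)$ is not defined. Their proof uses it as the cube of *side* $R$: the value of $E_{\rm sp}$ comes from (A1) and the Neumann gap $\pi^2/R^2$ of $Q_k$ (see the proof of [DE, Lemma 4.2]). I use the same convention. If $R$ is read as a radius, it must be replaced by $2R$ in the threshold, both in their argument and in this one.

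### 1.3 What is new

Put
$$
E_*=\frac{\mu\pi^2V_-}{2R^2\lceil R\rceil^dv_+}.
$$
Since $\lceil R\rceil<2R+1$, we have $E_*>E_{\rm sp}$. All eigenvalues are positive, so only positive energies matter. Throughout, we fix
$$
0<E<E_*,\qquad \kappa=1-E/E_* .
$$
Constants $C$ depend only on $E$ and the constants fixed in §1.1.

**Theorem 1 (level spacing).** *Under* (A1)–(A3), *for all $L\ge1$ and $\delta>0$,*
$$
\mathbb P\big(\operatorname{spac}_E(H_\omega)<\delta\big)\le CL^{4d}\delta .
$$

**Theorem 2 (Minami estimate).** *Under* (A1)–(A3), *for all $L\ge1$ and all bounded intervals $I\subset(-\infty,E]$,*
$$
\mathbb P\big(\operatorname{tr}\mathbf 1_I(H_\omega)\ge2\big)\le CL^{6d}|I|^2 .
$$

**Corollary 3.** *Estimates* (1), (2) *and* (3) *hold for every $E<E_*$, all $L\ge1$ and all $0<\delta<1$, under* (A1)–(A3) *alone.*

*Proof.* A probability is at most its own square root. So Theorem 1 gives
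$$
\mathbb P\big(\operatorname{spac}_E(H_\omega)<\delta\big)\le CL^{2d}\delta^{1/2}.
$$
Put $t=|\log\delta|$, so that $\delta^{1/2}=e^{-t/2}$. Then (1) follows from $t^{1/(9d)}\le1+t/2$, and (2) follows because $t^Ke^{-t/2}$ is bounded.

For (3), fix $E'\in(E,E_*)$. If $\delta\le E'-E$, apply Theorem 2 with $E'$ in place of $E$, and raise the bound to the power $2/3$. This bounds the probability in (3) by $CL^{4d}\delta^{4/3}$. If $\delta>E'-E$, the same bound holds trivially after increasing $C$. Finally, $\delta^{1/3}\le C_K|\log\delta|^{-K}$. ∎

Thus the main theorem of [DE] needs only Theorem 1, which is proved in §2.

**The idea and its sources.** The sum of the lowest $j$ eigenvalues is a concave function of $\omega$. If $E_j$ and $E_{j+1}$ nearly coincide, there are nearly optimal trial spaces whose energies have different slopes in $\omega$. The concave function then nearly has a corner. This is rare, because its slope in each variable is monotone and bounded.

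This is the mechanism of the isolation lemma of Mulmuley, Vazirani and Vazirani [MVV]. To see that the slopes differ, we use that the Neumann Laplacian on a cube has only one low mode. That idea is due to [DE], and Lemma 4 proves from scratch the form of it we need. The covering argument in §3 is a quantitative version of the classical bounds on singular sets of convex functions; see [AAC].

## 2. Proof of Theorem 1

### 2.1 Notation and two textbook facts

We define $H_\omega$ for all $\omega\in\mathbb R^\Gamma$, and write $e_k$ for the coordinate vectors of $\mathbb R^\Gamma$. Sums over $k$ now run over $\Gamma$. Since $H_\omega$ is a real operator, we work with real-valued functions. We extend $f\in H^1_0(\Lambda)$ by zero to an element of $H^1(\mathbb R^d)$, and write
$$
V_k[f]=\int V_kf^2,\qquad H_\omega[f]=\mu\|\nabla f\|^2+\sum_k\omega_kV_k[f].
$$
Here $\|\cdot\|$ is the $L^2$ norm. For a given $\omega$, let $\psi_1,\psi_2,\dots$ be orthonormal eigenfunctions belonging to $E_1,E_2,\dots$.

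*Ky Fan's principle* [Fa]. Put $S_j(\omega)=E_1(\omega)+\dots+E_j(\omega)$ and $S_0=0$. Then
$$
S_j(\omega)=\min\Big\{\sum_{i=1}^jH_\omega[f_i]:\ f_1,\dots,f_j\in H^1_0(\Lambda)\text{ orthonormal in }L^2\Big\}. \tag{4}
$$
Indeed, the sum equals $\sum_mc_mE_m$, where the numbers $c_m=\sum_i\langle f_i,\psi_m\rangle^2$ lie in $[0,1]$ and add up to $j$.

By (4), $S_j$ is a minimum of affine functions of $\omega$, so it is concave. By (4) and (A1),
$$
0\le S_j(\omega+he_k)-S_j(\omega)\le jv_+h\qquad(h\ge0). \tag{5}
$$

*The Poincaré inequality.* If $w\in H^1(Q_k)$ and $\int_{Q_k}w=0$, then expansion in a cosine series gives
$$
\int_{Q_k}w^2\le\frac{R^2}{\pi^2}\int_{Q_k}|\nabla w|^2 . \tag{6}
$$

### 2.2 The single-site potentials distinguish low-energy states

**Lemma 4.** *Let $\omega\in[0,1]^\Gamma$, and let $W$ be the span of two orthogonal eigenfunctions of $H_\omega$ with eigenvalues at most $E$. Give $W$ any inner product. Let $\alpha_k\le\beta_k$ be the eigenvalues of the quadratic form $V_k[\cdot]$ on $W$ with respect to it. Then*
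$$
\sum_k(\beta_k-\alpha_k)\ge\kappa\sum_k(\beta_k+\alpha_k).
$$

*Proof.* Let $\phi,\psi$ be an orthonormal basis of $W$ for the chosen inner product. Then $\alpha_k+\beta_k=V_k[\phi]+V_k[\psi]$.

Fix $k$. Since $W$ is two-dimensional, it contains some $w=c_1\phi+c_2\psi$ with $c_1^2+c_2^2=1$ and $\int_{Q_k}w=0$. By (A1), (6) and the Cauchy–Schwarz inequality,
$$
\alpha_k\le V_k[w]\le\frac{v_+R^2}{\pi^2}\int_{Q_k}\big(|\nabla\phi|^2+|\nabla\psi|^2\big).
$$
Each point lies in at most $\lceil R\rceil^d$ of the open cubes $Q_k$. Also, $\mu\|\nabla f\|^2\le H_\omega[f]\le E\|f\|^2$ for $f\in W$. Summing over $k$, and using the definition of $E_*$ and then (A2), we get
$$
2\sum_k\alpha_k\le\frac{E}{E_*}\,V_-\big(\|\phi\|^2+\|\psi\|^2\big)\le\frac E{E_*}\sum_k(\alpha_k+\beta_k).
$$
Subtract this inequality from $\sum_k(\alpha_k+\beta_k)$. ∎

### 2.3 Second differences

Fix $j\ge1$ and consider the event
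$$
B_j=\{\omega\in[0,1]^\Gamma:\ E_{j+1}(\omega)\le E,\ \ E_{j+1}(\omega)-E_j(\omega)<\delta\}.
$$
Put $h=N\delta/(\kappa V_-)$ and
$$
D_k(\omega)=2S_j(\omega)-S_j(\omega+he_k)-S_j(\omega-he_k).
$$
By concavity, $D_k\ge0$ everywhere.

**Step 1: $D_k$ has small expectation.** Freeze all couplings except $\omega_k=t$, and let $u(t)=S_j(\omega)-S_j(\omega-he_k)$. Then $D_k=u(t)-u(t+h)$, and $0\le u\le jv_+h$ by (5). Hence
$$
\int_0^1D_k\,dt=\int_0^hu(t)\,dt-\int_1^{1+h}u(t)\,dt\le jv_+h^2 .
$$
Since $D_k\ge0$, assumption (A3) gives
$$
\mathbb E\,D_k\le\rho_+jv_+h^2. \tag{7}
$$

**Step 2: $\sum_kD_k$ is large on $B_j$.** Let $\omega\in B_j$. Apply Lemma 4 to $W=\operatorname{span}(\psi_j,\psi_{j+1})$ with the $L^2$ inner product. By (A2) we have $\sum_k(\alpha_k+\beta_k)\ge2V_-$, so
$$
\sum_k(\beta_k-\alpha_k)\ge2\kappa V_- . \tag{8}
$$
Fix $k$. Choose an orthonormal basis $f,g$ of $W$ with $V_k[f]=\alpha_k$ and $V_k[g]=\beta_k$, and put $a=\sum_{i<j}V_k[\psi_i]$. In (4), use the trial family $\psi_1,\dots,\psi_{j-1},f$ at $\omega+he_k$, and the trial family $\psi_1,\dots,\psi_{j-1},g$ at $\omega-he_k$. This gives
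$$
\begin{aligned}
S_j(\omega+he_k)&\le S_{j-1}(\omega)+H_\omega[f]+h(a+\alpha_k),\\
S_j(\omega-he_k)&\le S_{j-1}(\omega)+H_\omega[g]-h(a+\beta_k).
\end{aligned}
$$
The trace of $H_\omega$ on $W$ is $H_\omega[f]+H_\omega[g]=E_j+E_{j+1}<2E_j+\delta$. Adding the two inequalities therefore gives
$$
D_k(\omega)\ge h(\beta_k-\alpha_k)-\delta .
$$
By (8) and the choice of $h$,
$$
\sum_kD_k(\omega)\ge2\kappa V_-h-N\delta=N\delta\qquad(\omega\in B_j). \tag{9}
$$

**Step 3: conclusion.** Markov's inequality, (7) and (9) give
$$
\mathbb P(B_j)\le\frac{N\rho_+jv_+h^2}{N\delta}=\frac{\rho_+v_+}{\kappa^2V_-^2}\,jN^2\delta .
$$
For $\omega\in[0,1]^\Gamma$ we have $H_\omega\ge-\mu\Delta$. The Dirichlet eigenvalues of $-\mu\Delta$ are $\mu\pi^2L^{-2}(m_1^2+\dots+m_d^2)$, with integers $m_i\ge1$. So $H_\omega$ has at most
$$
n:=\big(L\sqrt{E/\mu}/\pi\big)^d
$$
eigenvalues in $(-\infty,E]$. If $\operatorname{spac}_E(H_\omega)<\delta$, then $\omega\in B_j$ for some $j$ with $j+1\le n$. Summing over these $j$ gives
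$$
\mathbb P\big(\operatorname{spac}_E(H_\omega)<\delta\big)\le\frac{\rho_+v_+}{2\kappa^2V_-^2}\,n^2N^2\delta\le CL^{4d}\delta .
$$
This proves Theorem 1, and with it (1) and (2). ∎

## 3. Proof of Theorem 2

We now vary two couplings at a time. We may assume $I=[\lambda,\lambda+\delta]$ with $\lambda+\delta\le E$.

We need one more standard fact. For $\omega\in[0,1]^\Gamma$, the Feynman–Kac formula shows that the kernel of $e^{-tH_\omega}$ lies between $0$ and the kernel of $e^{t\mu\Delta}$ on $\mathbb R^d$; see [Da]. Hence, for every $k$,
$$
\sum_{i:\,E_i\le E}V_k[\psi_i]\le e^{E}\big\|V_k^{1/2}e^{-H_\omega/2}\big\|_{\rm HS}^2\le e^E(4\pi\mu)^{-d/2}v_+R^d=:A. \tag{10}
$$

Define
$$
F(\omega)=\min_{j\ge0}\big(S_j(\omega)-j\lambda\big).
$$
The minimum is attained when $j$ is the number of eigenvalues strictly below $\lambda$. The function $F$ is finite and concave on $\mathbb R^\Gamma$, hence continuous. For distinct $k,l\in\Gamma$, consider the convex set of approximate slopes
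$$
\Sigma_{kl}(\omega)=\big\{p\in\mathbb R^2:\ F(\omega+t_1e_k+t_2e_l)\le F(\omega)+p\cdot t+\delta\ \text{ for all }t\in\mathbb R^2\big\}.
$$
Put
$$
\eta=\frac{\kappa}{2N},\qquad \varepsilon=\frac{V_-\eta}{4}.
$$
A *cell* is a square $\varepsilon(z+[0,1]^2)$, with $z\in\mathbb Z^2$, that is contained in $[0,A]^2$. There are at most $(A/\varepsilon)^2$ cells.

**Step 1: a given cell is rarely contained in $\Sigma_{kl}$.** Fix $k\ne l$ and a cell $\mathcal C$. The set $\{\omega:\mathcal C\subset\Sigma_{kl}(\omega)\}$ is closed. Freeze all couplings except $(\omega_k,\omega_l)$, and regard $F$ as a function of this pair.

Suppose that $\mathcal C\subset\Sigma_{kl}$ at two points $x,y\in\mathbb R^2$. Then, for all $p,p'\in\mathcal C$,
$$
F(y)\le F(x)+p\cdot(y-x)+\delta,\qquad F(x)\le F(y)+p'\cdot(x-y)+\delta .
$$
Adding gives $(p'-p)\cdot(y-x)\le2\delta$. Taking $p'-p=(\pm\varepsilon,0)$ and $(0,\pm\varepsilon)$ yields $|x-y|_\infty\le2\delta/\varepsilon$. So all such points lie in one square of side $2\delta/\varepsilon$. By (A3),
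$$
\mathbb P\big(\mathcal C\subset\Sigma_{kl}(\omega)\big)\le(2\rho_+\delta/\varepsilon)^2. \tag{11}
$$

In the next two steps, let $\omega\in[0,1]^\Gamma$ be such that $H_\omega$ has at least two eigenvalues in $I$. We show that some $\Sigma_{kl}(\omega)$ contains a cell. Let $m$ be the number of eigenvalues strictly below $\lambda$. Then $E_{m+1},E_{m+2}\in I$. Put $W=\operatorname{span}(\psi_{m+1},\psi_{m+2})$.

**Step 2: choice of the two sites.** Give $W$ the inner product $\int(\sum_kV_k)fg$, and let $\phi,\psi$ be an orthonormal basis for it. Then $\sum_k(\alpha_k+\beta_k)=2$, and Lemma 4 gives $\sum_k(\beta_k-\alpha_k)\ge2\kappa$.

The eigenvalues of $\left(\begin{smallmatrix}x&z\\z&y\end{smallmatrix}\right)$ differ by $\sqrt{(x-y)^2+4z^2}\le|x-y|+|2z|$. With $\phi_\pm=(\phi\pm\psi)/\sqrt2$, this says
$$
\beta_k-\alpha_k\le\big|V_k[\phi]-V_k[\psi]\big|+\big|V_k[\phi_+]-V_k[\phi_-]\big| .
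$$
Hence one of the pairs $(f,g)=(\phi,\psi)$ and $(f,g)=(\phi_+,\phi_-)$ satisfies
$$
\sum_k\big|V_k[f]-V_k[g]\big|\ge\kappa,\qquad\sum_kV_k[f]=\sum_kV_k[g]=1 .
$$
The differences $V_k[f]-V_k[g]$ add up to zero. Their positive parts and their negative parts therefore each add up to at least $\kappa/2$. So there are sites $k\ne l$ with
$$
V_k[f]-V_k[g]\ge\eta,\qquad V_l[g]-V_l[f]\ge\eta . \tag{12}
$$

**Step 3: $\Sigma_{kl}(\omega)$ contains a cell.** Write
$$
\sigma(w)=(V_k[w],V_l[w]),\qquad p_0=\sum_{i\le m}\sigma(\psi_i),\qquad T=\Sigma_{kl}(\omega)\cap[0,A]^2 .
$$
The set $T$ is convex, and $F(\omega)=S_m(\omega)-m\lambda$.

Using the trial family $\psi_1,\dots,\psi_m$ in (4) shows that $p_0\in\Sigma_{kl}(\omega)$. If $w\in W$ and $\|w\|=1$, then $H_\omega[w]-\lambda\le\delta$. So the trial family $\psi_1,\dots,\psi_m,w$ shows that $p_0+\sigma(w)\in\Sigma_{kl}(\omega)$. By (10), both points lie in $T$.

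By (A2), $V_-\|f\|^2\le1$. Thus $p_0+V_-\sigma(f)$ lies on the segment from $p_0$ to $p_0+\sigma(f/\|f\|)$, and so belongs to $T$. The same holds for $g$. By convexity,
$$
T\supset p_0+V_-M\,[0,\tfrac12]^2,\qquad M=\begin{pmatrix}V_k[f]&V_k[g]\\V_l[f]&V_l[g]\end{pmatrix}.
$$
The entries of $M$ are nonnegative, so (12) gives $|Ms|_\infty\ge\eta|s|_\infty$ for all $s\in\mathbb R^2$. (Use the first row if $|s_1|\ge|s_2|$, and the second row otherwise.) Hence $M$ is invertible, and $M[0,\frac12]^2$ contains a closed axis-parallel square of side $\eta/2$. Therefore $T$ contains such a square of side $V_-\eta/2=2\varepsilon$, and this square contains a cell.

**Step 4: conclusion.** Sum (11) over all pairs $k\ne l$ and all cells. Since $\varepsilon=\kappa V_-/(8N)$,
$$
\mathbb P\big(\operatorname{tr}\mathbf 1_I(H_\omega)\ge2\big)\le N^2\Big(\frac A\varepsilon\Big)^2\Big(\frac{2\rho_+\delta}{\varepsilon}\Big)^2=\Big(\frac{128\,A\rho_+}{\kappa^2V_-^2}\,N^3\delta\Big)^2\le CL^{6d}|I|^2 .
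$$
This proves Theorem 2. ∎

## 4. Remarks

1. The powers of $\delta$ and $|I|$ in Theorems 1 and 2 are those given by Minami's lattice estimate. The powers of $L$ are larger than the lattice power $L^{2d}$, and I have not optimized them. As in [DE], the results are restricted to low energies. Here the restriction enters only through Lemma 4.

2. The proof of Theorem 2 uses the densities only in (11). For arbitrary independent $[0,1]$-valued couplings it gives the bound $CL^{4d}\,s(CL^d|I|)^2$, where $s(r)=\sup_{k,a}\mathbb P(\omega_k\in[a,a+r])$.

3. In [DE, §6], simplicity of the spectrum and Poisson statistics are deduced from localization and (1)–(3). Those deductions are not repeated here. Corollary 3 supplies (1)–(3) without the Lipschitz condition or the lower bound on the density.

## References

[AAC] G. Alberti, L. Ambrosio, P. Cannarsa, *On the singularities of convex functions*, Manuscripta Math. 76 (1992), 421–435.

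[CGK] J.-M. Combes, F. Germinet, A. Klein, *Poisson statistics for eigenvalues of continuum random Schrödinger operators*, Anal. PDE 3 (2010), 49–80. Erratum: Anal. PDE 7 (2014), 1235–1236.

[Da] E. B. Davies, *Heat Kernels and Spectral Theory*, Cambridge University Press, 1989.

[DE] A. Dietlein, A. Elgart, *Level spacing and Poisson statistics for continuum random Schrödinger operators*, J. Eur. Math. Soc. 23 (2021), 1257–1293; arXiv:1712.03925.

[Fa] K. Fan, *On a theorem of Weyl concerning eigenvalues of linear transformations I*, Proc. Nat. Acad. Sci. USA 35 (1949), 652–655.

[HH] S. Herschenfeld, P. D. Hislop, *Local eigenvalue statistics for higher-rank Anderson models after Dietlein–Elgart*, arXiv:2208.03598.

[Kl] F. Klopp, *Inverse tunneling estimates and applications to the study of spectral statistics of random operators on the real line*, J. Reine Angew. Math. 690 (2014), 79–113.

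[Mi] N. Minami, *Local fluctuation of the spectrum of a multidimensional Anderson tight binding model*, Comm. Math. Phys. 177 (1996), 709–725.

[MVV] K. Mulmuley, U. V. Vazirani, V. V. Vazirani, *Matching is as easy as matrix inversion*, Combinatorica 7 (1987), 105–113.
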